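\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\ccc}{\mathcal{C}}
\newcommand{\ddd}{\mathcal{D}}
\newcommand{\fff}{\mathcal{F}}
\newcommand{\hhh}{\mathcal{H}}
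\newcommand{\kkk}{\mathcal{K}}
\newcommand{\ooo}{\mathcal{O}}
\newcommand{\ppp}{\mathcal{P}}
\newcommand{\ttt}{\mathcal{T}}
\newcommand{\uuu}{\mathcal{U}}

\title{On enhancements of deformed non-commutative schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that passing from a dg category to its triangulated homotopy category can erase both a deformation and an obstruction, even for smooth and proper non-commutative schemes. As a consequence, over every field, an admissible subcategory of the derived category of a smooth projective variety can have inequivalent enhancements, and Kuznetsov's conjecture on splitting functors is false. We also construct an Ext-finite triangulated category with a full exceptional collection which has no enhancement.
\end{abstract}

\maketitle

\section{Introduction}

Enhancements of triangulated categories go back to Bondal and Kapranov \cite{BK2}. They have become the standard models for non-commutative schemes, largely because of compact generation. The derived category of a quasi-compact quasi-separated scheme is that of a dg algebra by Bondal and Van den Bergh \cite{BV}, and Lowen and Van den Bergh showed in \cite{LV} that, in the separated case, this survives infinitesimal non-commutative deformation. The deformation theory used there, like most of the subject, is formulated for a chosen enhancement. This leaves a basic question: for the categories which resemble $D^b(X)$ with $X$ smooth and projective, is the enhancement a property of the triangulated category, or is it additional data?

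For $D^b(X)$ itself it is a property. Fully faithful functors between such categories are Fourier-Mukai by Orlov \cite{O1}, and the uniqueness of enhancements, conjectured in \cite{BLL}, was proved by Lunts and Orlov \cite{LO} and extended to many other derived categories (see e.g. \cite{An}, \cite{CNS}). Uniqueness is also known for the Kuznetsov components of certain Fano varieties \cite{LPZ}. In the other direction, there are triangulated categories with several models \cite{Sch}, \cite{DS} or with none \cite{MSS}, and Rizzardo and Van den Bergh found examples of both kinds which are linear over a field \cite{RV2}, \cite{RV3}. These examples are far from being Ext-finite. To our knowledge the question has remained open for admissible subcategories of $D^b(X)$, and even for categories with a full exceptional collection (see \cite{CS2} for a survey).

In this paper we show that uniqueness and existence both fail. Throughout, $k$ is an arbitrary field, and categories, functors and enhancements are $k$-linear. Our first main result is the following (see Theorem \ref{thmunique}).

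\begin{theorem}\label{intro1}
There are smooth projective schemes $V$, $V'$ over $k$ and admissible subcategories $\aaa \subseteq D^b(V)$, $\aaa' \subseteq D^b(V')$ which are equivalent as triangulated categories, but whose natural enhancements are not quasi-equivalent. The two enhancements have different Hochschild cohomology. One can take $\aaa$ to have a full exceptional collection of ten objects.
\end{theorem}

Hence Orlov's theorem does not extend to admissible subcategories, and Kuznetsov's conjecture that splitting functors are Fourier-Mukai \cite[Conjecture 3.7]{Ku1} is false (Corollary \ref{corsplit}). The two enhancements are fibres of one deformation, and such a deformation can have moduli (see Theorem \ref{thmmoduli}).

\begin{theorem}\label{intro2}
Over an uncountable algebraically closed field, there is a triangulated category with a full exceptional collection of ten objects which has uncountably many pairwise inequivalent enhancements. All of these come from admissible embeddings into derived categories of smooth projective schemes.
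\end{theorem}

In the same way as a deformation can be invisible on the triangulated level, so can an obstruction. This leads to our second main result (see Theorem \ref{thmexist}).

\begin{theorem}\label{intro3}
For $d \geq 6$ there is an Ext-finite triangulated category $\kkk$ with a semi-orthogonal decomposition $\kkk = \langle D^b(\PP^d), D^b(\PP^d) \rangle$ which has no enhancement.
\end{theorem}

The category $\kkk$ has a full exceptional collection, so it is saturated in the sense of \cite{BK1}. For $k = \Q$, Theorems \ref{intro1} and \ref{intro3} also hold for enhancements by stable $\infty$-categories (Remark \ref{remtop}).

The proofs are based upon a gap between two dimensions. If $X$ is smooth and projective of dimension $d$, then $\Ext$ groups between sheaves vanish above degree $d$, whereas the Hochschild cohomology $HH^n(X,L)$ with values in a line bundle can be non-zero up to $n = 2d$. Concretely, a class $\eta \in HH^n(X,L)$ defines a kernel $K_{\eta}$ on $X \times X$ with two cohomology sheaves, and we glue two copies of $D^b(X)$ along $K_{\eta}$. The action of $\eta$ respects the canonical filtration of every complex. For $n \geq d+4$, this confines its effect to degrees which play no role in the triangulated structure of the gluing.

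The idea of exploiting this gap is not ours. It appears in the non-uniqueness of Fourier-Mukai kernels found by Canonaco and Stellari \cite{CS1}, and it is the source of the non-Fourier-Mukai functors of Rizzardo, Van den Bergh and Neeman \cite{RV1}, which were combined with gluing in \cite{RRV}. The principle that a finite part of an enhancement suffices to determine, or to construct, a triangulation underlies \cite{RV2} and \cite{RV3}. What we add is a filtered construction which applies these ideas to whole categories while staying in the Ext-finite setting.

\section{Gluing and reflections}

In this section we collect the formal part of the argument. After recalling the gluing of dg categories, we describe how a full subcategory of a triangulated category, although not closed under cones, can inherit triangles. Proposition \ref{propcompare} compares such structures, and Proposition \ref{proptria} shows when they satisfy the axioms.

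\subsection{Gluing of dg categories}\label{parglue}

We use cohomological gradings. An \emph{enhancement} of a triangulated category is a pretriangulated dg category $\ccc$ together with an exact equivalence from $H^0\ccc$ to the given category. A bimodule $M$ over a dg category $\ccc$ consists of complexes $M(a,b)$, contravariant in $a$ and covariant in $b$. For a complex of bimodules, $\Tot(M^0 \to M^1 \to \cdots)$ denotes the total bimodule $M^0 \oplus M^1[-1] \oplus \cdots$.

The \emph{gluing} $\ccc_M$ is the dg category with objects $x = (a,b,\phi)$, where $a, b \in \ccc$ and $\phi \in Z^0M(a,b)$, and with
$$\ccc_M(x,x') = \Tot\big(\ccc(a,a') \oplus \ccc(b,b') \lra M(a,b')\big), \qquad (f,g) \longmapsto \phi' f - g \phi .$$
It is functorial in the pair $(\ccc,M)$, and it is pretriangulated if $\ccc$ is \cite[\S 4]{KL}. There is a long exact sequence
\begin{multline}\label{eqles}
\cdots \lra H^{i-1}M(a,b') \lra H^i\ccc_M(x,x') \\
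\lra H^i\ccc(a,a') \oplus H^i\ccc(b,b') \lra H^iM(a,b') \lra \cdots
\end{multline}
which is natural in $x$, $x'$ and $(\ccc,M)$. A closed morphism $x \to x'$ of degree zero consists of closed morphisms $f$, $g$ and a homotopy between $\phi' f$ and $g\phi$. By \eqref{eqles}, it is invertible in $H^0\ccc_M$ if $f$ and $g$ are invertible in $H^0\ccc$.

The dg functors $i_1(a) = (a,0,0)$ and $i_2(b) = (0,b,0)$ are fully faithful, and
\begin{equation}\label{eqsod}
\ccc_M(i_2b, i_1a) = 0, \qquad \ccc_M(i_1a,i_2b) = M(a,b)[-1].
\end{equation}
If $\ccc$ is pretriangulated, every $x$ lies in a triangle $i_2b \to x \to i_1a \to i_2b[1]$, so that $H^0\ccc_M = \langle i_1 H^0\ccc, i_2 H^0\ccc\rangle$.

\subsection{Induced triangles}

By a \emph{pair} $(\uuu,\kkk)$ we mean a triangulated category $\uuu$ with a full additive subcategory $\kkk$. A \emph{$\kkk$-cone} is a cone in $\uuu$ of a morphism between objects of $\kkk$. For instance, $x$ and $x[1]$ are $\kkk$-cones for $x \in \kkk$.

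\begin{definition}
A \emph{reflection} of $C \in \uuu$ is a morphism $\rho: C \to rC$ with $rC \in \kkk$ such that $\Hom(\rho,z)$ is bijective for all $z \in \kkk$. It is \emph{strong} if $\Hom(\rho[1],z)$ is also bijective for all $z \in \kkk$. The pair is \emph{reflective} if every $\kkk$-cone has a reflection.
\end{definition}

Reflections are unique up to unique isomorphism. They define a $k$-linear functor $r$ on the objects which have one, and we take $r$ to be the identity on $\kkk$. For a reflective pair we put
$$\Sigma: \kkk \lra \kkk, \qquad \Sigma x = r(x[1]).$$
Applying $r$ to a triangle $x \to y \to C \to x[1]$ of $\uuu$ with $x,y \in \kkk$ gives a sequence $x \to y \to rC \to \Sigma x$. The sequences isomorphic to one of these are called the \emph{induced triangles} of $\kkk$. For the pair $(\uuu,\uuu)$ we recover the given triangulation.

\begin{definition}
A \emph{comparison functor} $G: (\uuu,\kkk) \to (\uuu',\kkk')$ is an exact functor $\uuu \to \uuu'$ which restricts to an equivalence $\kkk \to \kkk'$ and is bijective on $\Hom(x[1],y)$ for all $x,y \in \kkk$.
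\end{definition}

\begin{proposition}\label{propcompare}
Let $G: (\uuu,\kkk) \to (\uuu',\kkk')$ be a comparison functor. If one of the pairs is reflective, so is the other. In this case the equivalence $G: \kkk \to \kkk'$ commutes with $\Sigma$ up to a natural isomorphism, and it identifies the induced triangles on both sides.
\end{proposition}

\begin{proof}
Let $C$ be the cone of a morphism $x \to y$ in $\kkk$, and let $z \in \kkk$. The five lemma, applied to
\begin{equation}\label{eqfive}
\Hom(y[1],z) \to \Hom(x[1],z) \to \Hom(C,z) \to \Hom(y,z) \to \Hom(x,z),
\end{equation}
shows that $G$ is bijective on $\Hom(C,z)$. Hence $\rho: C \to z$ is a reflection if and only if $G\rho$ is one, and up to isomorphism every reflection of $GC$ is of this form. Every morphism of $\kkk'$ is isomorphic to the image of a morphism of $\kkk$, so the same is true of the triangles on such morphisms. The claims now follow from the uniqueness of reflections.
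\end{proof}

\subsection{The axioms}

\begin{proposition}\label{proptria}
Let $(\uuu,\kkk)$ be a pair. Suppose:
\begin{enumerate}
\item Every $\kkk$-cone has a strong reflection.
\item $\Sigma: \kkk \to \kkk$ is an equivalence.
\end{enumerate}
Then $\Sigma$ and the induced triangles make $\kkk$ into a triangulated category.
\end{proposition}

\begin{proof}
Axioms (TR1) and (TR3) follow by applying $r$ to the same axioms in $\uuu$. Let $x \to y \to C \to x[1]$ be a triangle with $x,y \in \kkk$. Lemma \ref{lemtria}, applied to its rotation $y \to C \to x[1] \to y[1]$, shows that induced triangles are stable under forward rotation.

For composable morphisms $f$, $g$ in $\kkk$, choose an octahedron in $\uuu$ and apply $r$ to it. The triangles on $f$, $g$ and $gf$ go to induced triangles by definition. The fourth triangle $C_f \to C_{gf} \to C_g \to C_f[1]$ goes to an induced triangle by Lemma \ref{lemtria}. This proves (TR4). Since $\Sigma$ is an equivalence, stability under backward rotation follows from the other axioms \cite[\S 2]{May}.
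\end{proof}

\begin{lemma}\label{lemtria}
Let $(\uuu,\kkk)$ be reflective and let $C \to C' \to C'' \to C[1]$ be a triangle in which $C$ and $C'$ have strong reflections. Then $C''$ and $C[1]$ have reflections, there is a natural identification $r(C[1]) = \Sigma rC$, and $rC \to rC' \to rC'' \to \Sigma rC$ is an induced triangle.
\end{lemma}

\begin{proof}
As $\rho: C \to rC$ is strong, the composition $C[1] \to (rC)[1] \to \Sigma rC$ is a reflection. Complete $\rho$ and $\rho': C' \to rC'$ to a morphism from the given triangle to a triangle $rC \to rC' \to D \to (rC)[1]$. By the five lemma, as in \eqref{eqfive}, the morphism $C'' \to D$ induces a bijection on $\Hom(-,z)$ for $z \in \kkk$. So $C'' \to D \to rD$ is a reflection, and $r$ sends the two triangles to isomorphic sequences.
\end{proof}

\section{Filtered complexes}

From now on, $X$ is a smooth projective variety of dimension $d$ with $H^0(X,\ooo_X) = k$, and $D^b(X)$ is the bounded derived category of coherent sheaves. In this section we single out the part of a bimodule which respects filtrations, and we bound its cohomology (Lemma \ref{lembound}). This is the only estimate in the paper.

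\subsection{Kernels and bimodules}\label{parkernels}

Let $\ttt$ be the dg category of bounded complexes of injective quasi-coherent sheaves with coherent cohomology (with a bound on cardinalities, to keep it small). Then $H^0\ttt = D^b(X)$. For $K \in D^b(X \times X)$ put $\Phi_K(b) = Rp_{2\ast}(K \otimes^L p_1^{\ast}b)$.

We use To\"en's theorem \cite[\S 8]{To} in the following form. The assignment $K \mapsto \RHom(-,\Phi_K(-))$ identifies $D^b(X \times X)$ with the full subcategory of the derived category of $\ttt$-bimodules consisting of those $M$ for which every $M(a,b)$ has finite dimensional total cohomology. We write $\Phi_M$ for the functor corresponding to such an $M$. The diagonal bimodule $\Delta = \ttt(-,-)$ corresponds to $\ooo_{\Delta}$.

For a line bundle $L$ on $X$, let $L_{\Delta}$ be its direct image under the diagonal, and put
$$HH^n(X,L) = \Hom_{X \times X}(\ooo_{\Delta}, L_{\Delta}[n]).$$
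Serre duality on $X \times X$ gives
\begin{equation}\label{eqtop}
HH^{2d}(X,L) = H^0(X, \omega_X^2 \otimes L^{-1})^{\ast}.
\end{equation}

We say that a $\ttt$-bimodule $M$ has \emph{amplitude} $[r,s]$ if $M(a,b)$ has its cohomology in degrees $[r,s]$ whenever $a$ and $b$ are quasi-isomorphic to sheaves. Since $\Ext^i$ between coherent sheaves vanishes for $i > d$, a bimodule with kernel $L_{\Delta}[n]$ has amplitude $[-n,d-n]$. In particular, $\Delta$ has amplitude $[0,d]$.

\subsection{The filtered part of a bimodule}

A \emph{filtered object} is an object $a \in \ttt$ with an increasing filtration by subcomplexes $a_{\leq i} \in \ttt$, for $i \in \mathbb{Z}$, such that $a_{\leq i} = 0$ for $i \ll 0$ and $a_{\leq i} = a$ for $i \gg 0$. The filtration splits in each degree, and $\gr_i a = a_{\leq i}/a_{\leq i-1}$ lies in $\ttt$. The filtered objects, with the complexes of filtration preserving maps, form a dg category $\fff$. It is pretriangulated: shifts and cones are formed in each step of the filtration.

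For a $\ttt$-bimodule $M$ and filtered objects $a$, $b$ we put
$$FM(a,b) = \bigcap_i \ker\big(M(a,b) \lra M(a_{\leq i}, b/b_{\leq i})\big).$$
We regard $M$ as an $\fff$-bimodule by forgetting filtrations. Then $FM$ is an $\fff$-sub-bimodule of $M$, and $F\Delta = \fff(-,-)$. Every morphism of $\ttt$-bimodules $M \to M'$ maps $FM$ into $FM'$.

\begin{definition}
A filtered object $a$ has \emph{width $\leq c$} if, for every $i$, the cohomology of $\gr_i a$ lies in degrees $[i-c,i]$. It is a \emph{Postnikov object} if it has width $\leq 0$.
\end{definition}

Every object of $\ttt$ is an iterated cone of injective resolutions of its shifted cohomology sheaves, up to homotopy equivalence. It is therefore isomorphic in $H^0\ttt$ to a Postnikov object. The cone in $\fff$ of a morphism between objects of width $\leq c$ has width $\leq c+1$.

\begin{lemma}\label{lembound}
Let $M$ have amplitude $[r,s]$, let $a$ have width $\leq c$ and let $b$ be a Postnikov object. Then:
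\begin{enumerate}
\item $FM(a,b)$ has its cohomology in degrees $\leq s+c$.
\item $(M/FM)(a,b)$ has its cohomology in degrees $\geq r+1$.
\end{enumerate}
In particular, $H^i\fff(a,b) \to H^i\ttt(a,b)$ is bijective for $i \leq 0$.
\end{lemma}

\begin{proof}
A bimodule takes degreewise split sequences in either variable to short exact sequences. Hence $FM(a,b)$ has a finite filtration with subquotients $M(\gr_i a, \gr_j b)$ for $j \leq i$, and $(M/FM)(a,b)$ has one with the same subquotients for $j > i$. The object $\gr_i a$ is an iterated extension of sheaves placed in degrees $[i-c,i]$, and $\gr_j b$ is a sheaf placed in degree $j$. So $M(\gr_i a,\gr_j b)$ has its cohomology in degrees $[r+j-i,\ s+j-i+c]$. This gives (1) and (2). The last statement is (2) for $M = \Delta$.
\end{proof}

\subsection{Filtered gluing}

For an $\fff$-bimodule $Z$, consider the triangulated category $\uuu(Z) = H^0\fff_Z$ and its full subcategory
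$$\kkk(Z) = \{ (a,b,\phi) \,\, | \,\, a \text{ and } b \text{ are Postnikov objects}\}.$$
We call a morphism of $\fff$-bimodules $Z \to Z'$ an \emph{approximation} if the map $H^iZ(a,b) \to H^iZ'(a,b)$ is bijective for $-2 \leq i \leq 0$ and all Postnikov objects $a$, $b$.

\begin{proposition}\label{propapprox}
\leavevmode
\begin{enumerate}
\item An approximation $Z \to Z'$ induces a comparison functor
$$(\uuu(Z),\kkk(Z)) \lra (\uuu(Z'),\kkk(Z')).$$
\item If $M$ is a $\ttt$-bimodule, an approximation $Z \to M$ induces a comparison functor
$$(\uuu(Z),\kkk(Z)) \lra (H^0\ttt_M,H^0\ttt_M).$$
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases we have a dg functor between pretriangulated dg categories, hence an exact functor. By \eqref{eqles}, Lemma \ref{lembound} and the five lemma, it is bijective on $H^0$ and $H^{-1}$ of the morphism complexes between objects of $\kkk(Z)$.

It remains to check essential surjectivity. The isomorphism class of $(a,b,\phi)$ depends only on $a$, $b$ and the cohomology class of $\phi$. In (1), this class lifts to $H^0Z(a,b)$. In (2), we first replace $a$ and $b$ by isomorphic Postnikov objects, transport the class of $\phi$, and then lift it.
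\end{proof}

\section{Deformations}

In this section we deform a gluing of two copies of $D^b(X)$ by a Hochschild class of $X$. We show that a class of large degree leaves the triangulated category unchanged (Theorem \ref{thminvisible}), while a non-zero class changes the dg category (Proposition \ref{prophoch}). Theorems \ref{intro1} and \ref{intro2} are then deduced.

\subsection{The family}

Fix a line bundle $L$, an integer $n \geq 2$ and an h-injective $\ttt$-bimodule $N$ with kernel $L_{\Delta}[n]$. Every class in $HH^n(X,L)$ is represented by a morphism of bimodules $\eta: \Delta \to N$. We put
$$M_{\eta} = \Tot(\Delta \xrightarrow{\ \eta\ } N), \qquad \ddd_{\eta} = \ttt_{M_{\eta}}.$$
Up to quasi-equivalence, $\ddd_{\eta}$ depends only on the class of $\eta$. The kernel $K_{\eta}$ of $M_{\eta}$ lies in a triangle
\begin{equation}\label{eqkernel}
L_{\Delta}[n-1] \lra K_{\eta} \lra \ooo_{\Delta} \xrightarrow{\ \eta\ } L_{\Delta}[n].
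\end{equation}
Gluing along a rank two vector bundle gives the derived category of its projectivization. So one may think of $\ddd_0$ as a graded $\PP^1$-bundle $\PP(\ooo_X \oplus L[n-1])$, and of $\ddd_{\eta}$ as a non-commutative deformation of it, in the spirit of \cite{VdB}.

We will use Orlov's gluing theorem \cite[Theorem 4.15]{O2}: the gluing of the derived categories of two smooth projective varieties, along a bimodule whose values have finite dimensional total cohomology, is quasi-equivalent to an admissible subcategory of $D^b(V)$, with its natural enhancement, for some smooth projective $V$. This applies to every $\ddd_{\eta}$. In particular, $\ddd_{\eta}$ is smooth and proper.

\subsection{The triangulated category is constant}

\begin{theorem}\label{thminvisible}
Suppose $n \geq d+4$. Then for every $\eta \in HH^n(X,L)$ there is an exact equivalence $H^0\ddd_{\eta} \cong H^0\ddd_0$.
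\end{theorem}

\begin{proof}
Consider the morphisms of $\fff$-bimodules
$$M_{\eta} = \Tot(\Delta \xrightarrow{\eta} N) \longleftarrow Z_{\eta} = \Tot(F\Delta \xrightarrow{\eta} N) \lra Z = \Tot(F\Delta \xrightarrow{0} N/FN).$$
The second one is well defined because $\eta(F\Delta) \subseteq FN$. Note that $Z$ does not depend on $\eta$.

We evaluate on two Postnikov objects and apply Lemma \ref{lembound}. The first morphism is injective with cokernel $\Delta/F\Delta$, whose cohomology lies in degrees $\geq 1$. It is thus bijective on $H^i$ for $i \leq 0$. The second is surjective with kernel $FN[-1]$, whose cohomology lies in degrees $\leq d-n+1 \leq -3$. It is thus bijective on $H^i$ for $i \geq -2$. So both are approximations, and Proposition \ref{propapprox} gives comparison functors
$$(H^0\ddd_{\eta},H^0\ddd_{\eta}) \longleftarrow (\uuu(Z_{\eta}),\kkk(Z_{\eta})) \lra (\uuu(Z),\kkk(Z)).$$
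By Proposition \ref{propcompare}, the pair on the right is reflective, and $H^0\ddd_{\eta}$ with its shift and triangles is equivalent to $\kkk(Z)$ with $\Sigma$ and the induced triangles. The latter is independent of $\eta$.
\end{proof}

\begin{remark}
The dg functors in this proof are bijective on $H^i$ of the morphism complexes between objects of $\kkk(Z_{\eta})$ for all $d-n+3 \leq i \leq 0$. Taking $n = 2d$ and $d$ large, we can therefore make $\ddd_{\eta}$ and $\ddd_0$ agree in any prescribed range $[-m,0]$.
\end{remark}

\subsection{The dg category is not constant}

The Hochschild cohomology of a gluing fits into a long exact sequence (see \cite{Ke}, \cite[Theorem 7.7]{Ku2}). For $\ddd_{\eta}$ it reads
\begin{multline}\label{eqhoch}
\cdots \lra HH^i(\ddd_{\eta}) \lra HH^i(X) \oplus HH^i(X) \xrightarrow{\ \chi^i_{\eta}\ } \Ext^i(K_{\eta},K_{\eta}) \\
\lra HH^{i+1}(\ddd_{\eta}) \lra \cdots .
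\end{multline}
Here a pair $w = (v,v')$ defines a natural transformation $w_K: K \to K[i]$ on $D^b(X \times X)$, namely the difference of the left action of $v$ and the right action of $v'$, and $\chi^i_{\eta}(w) = w_{K_{\eta}}$.

\begin{proposition}\label{prophoch}
If $\eta \neq 0$ in $HH^n(X,L)$, then $\dim HH^1(\ddd_{\eta}) < \dim HH^1(\ddd_0)$.
\end{proposition}

\begin{proof}
The image of $\chi^0_{\eta}$ is spanned by the identity. Hence
$$\dim HH^1(\ddd_{\eta}) = \dim \End(K_{\eta}) - 1 + \dim \ker \chi^1_{\eta},$$
and likewise for $0$ in place of $\eta$. We compare the terms separately. Put $L' = L_{\Delta}[n-1]$. Since $n \geq 2$, we have
\begin{equation}\label{eqneg}
\Hom(L'[j],\ooo_{\Delta}) = 0 \quad \text{for } j \geq 0.
\end{equation}

As $K_0 = \ooo_{\Delta} \oplus L'$, we get $\dim\End(K_0) = 2 + \dim\Hom(\ooo_{\Delta},L')$. By \eqref{eqneg}, an endomorphism of $K_{\eta}$ extends uniquely to an endomorphism of the triangle \eqref{eqkernel}. It acts on $\ooo_{\Delta}$ and on $L'$ by scalars, and these are equal because $\eta \neq 0$. If they vanish, the endomorphism factors as $K_{\eta} \to \ooo_{\Delta} \to L' \to K_{\eta}$. Thus $\dim\End(K_{\eta}) \leq 1 + \dim\Hom(\ooo_{\Delta},L')$.

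Next let $w \in \ker\chi^1_{\eta}$. By naturality, $w_{\ooo_{\Delta}}$ is killed by the map $\Ext^1(\ooo_{\Delta},\ooo_{\Delta}) \to \Ext^1(K_{\eta},\ooo_{\Delta})$, and $w_{L'}$ is killed by the map $\Ext^1(L',L') \to \Ext^1(L',K_{\eta})$. Both maps are injective by \eqref{eqneg}. So $w_{K_0} = 0$, that is, $\ker\chi^1_{\eta} \subseteq \ker\chi^1_0$.
\end{proof}

\begin{remark}
The image of $\chi^1_0$ consists of diagonal matrices. So \eqref{eqhoch} embeds the off-diagonal entry $\Ext^1(\ooo_{\Delta},L') = HH^n(X,L)$ into $HH^2(\ddd_0)$. Although $\eta$ has large degree on $X$, it is a class of the usual degree for deformations of the glued category.
\end{remark}

\subsection{Non-uniqueness of enhancements}

\begin{theorem}\label{thmunique}
Suppose $d \geq 4$. There are admissible subcategories $\aaa \subseteq D^b(V)$ and $\aaa' \subseteq D^b(V')$, with $V$ and $V'$ smooth and projective, such that:
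\begin{enumerate}
\item Both have a semi-orthogonal decomposition $\langle D^b(X), D^b(X)\rangle$.
\item There is an exact equivalence $\aaa \cong \aaa'$.
\item The natural enhancements of $\aaa$ and $\aaa'$ have $HH^1$ of different dimensions. In particular, they are not quasi-equivalent.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $L = \omega_X^2$ and $n = 2d \geq d+4$. By \eqref{eqtop} there is a non-zero class $\eta \in HH^n(X,L)$. Let $\aaa$ and $\aaa'$ be realizations of $\ddd_{\eta}$ and $\ddd_0$ given by Orlov's gluing theorem, and apply Theorem \ref{thminvisible} and Proposition \ref{prophoch}.
\end{proof}

Theorem \ref{intro1} is the case $X = \PP^4$.

\begin{corollary}\label{corsplit}
With the notations of Theorem \ref{thmunique}, let $\Psi$ be the composition
$$D^b(V) \lra \aaa \cong \aaa' \lra D^b(V'),$$
where the first functor is an adjoint of the inclusion. Then $\Psi$ is a splitting functor in the sense of \cite[\S 3]{Ku1}. It is not isomorphic to a Fourier-Mukai functor, even if the isomorphism is not required to commute with shifts.
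\end{corollary}

\begin{proof}
The kernel and the image of $\Psi$ are admissible, and $\Psi$ is fully faithful on an orthogonal of its kernel. So it is splitting. A Fourier-Mukai functor lifts to a quasi-functor between the natural enhancements. If it were isomorphic to $\Psi$, this lift would restrict to a quasi-equivalence between the enhancements of $\aaa$ and $\aaa'$.
\end{proof}

\subsection{Moduli of enhancements}

\begin{theorem}\label{thmmoduli}
Let $k$ be uncountable and algebraically closed. Take $X = \PP^4$, $L = \omega_X^2(-3)$ and $n = 8$. Then the $\ddd_{\eta}$ are enhancements of one triangulated category, and they fall into uncountably many quasi-equivalence classes.
\end{theorem}

\begin{proof}
The first claim is Theorem \ref{thminvisible}. By \eqref{eqtop}, the space $HH^8(X,L)$ has dimension $35$. The group $\mathrm{PGL}_5$, of dimension $24$, acts on its space of lines $\PP^{34}$, which is therefore not a countable union of orbits. So it suffices to show that, for fixed $\eta$, the lines $[\eta']$ with $\ddd_{\eta'} \simeq \ddd_{\eta}$ lie in countably many orbits.

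Each $\ddd_{\eta'}$ has the standard full exceptional collection
$$i_1\ooo, \dots, i_1\ooo(4),\ i_2\ooo, \dots, i_2\ooo(4).$$
A quasi-equivalence $\ddd_{\eta'} \simeq \ddd_{\eta}$ carries it to an exceptional collection in $\ddd_{\eta}$. By Proposition \ref{propcount}, there are only countably many of those up to isomorphism.

Suppose $\eta'$ and $\eta''$ give rise to the same collection. We then have a quasi-equivalence $\ddd_{\eta'} \simeq \ddd_{\eta''}$ which matches the standard collections. It restricts to a quasi-autoequivalence of each of the two copies of $\ttt$, fixing $\ooo$ up to isomorphism. By \cite{BO}, and the uniqueness of kernels of equivalences \cite{O1}, these are induced by automorphisms of $\PP^4$. By \eqref{eqsod} we obtain $K_{\eta'} \cong (g_1 \times g_2)^{\ast}K_{\eta''}$ for some $g_1,g_2 \in \mathrm{PGL}_5$. Both kernels have the diagonal as support, so $g_1 = g_2$. Since \eqref{eqkernel} is the truncation triangle of the kernel, $[\eta']$ and $[\eta'']$ lie in the same orbit.
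\end{proof}

\section{Obstructed deformations}

We now turn to kernels with three cohomology sheaves. Two Hochschild classes $\alpha$ and $\beta$ can only be the Postnikov invariants of such a kernel if $\beta\alpha = 0$. In \S \ref{parconstruct} we show that, if the obstruction $\beta\alpha$ has large degree, the gluing exists as a triangulated category whether or not it vanishes. In \S \ref{parnoenh} we show that an enhancement would force it to vanish, for suitable classes on $\PP^d$.

\subsection{Gluing in spite of an obstruction}\label{parconstruct}

Consider morphisms of $\ttt$-bimodules
$$\Delta \xrightarrow{\ \alpha\ } N_1 \xrightarrow{\ \beta\ } N_2,$$
where $N_1$ has a kernel in $D^b(X \times X)$, and $N_2$ has kernel $L_{\Delta}[n]$ with $n \geq d+6$. We make no assumption on $\beta\alpha$. Since $\beta\alpha(F\Delta) \subseteq FN_2$, we can form the $\fff$-bimodule
$$Z = \Tot(F\Delta \xrightarrow{\ \alpha\ } N_1 \xrightarrow{\ \beta\ } N_2/FN_2).$$

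\begin{lemma}\label{lemreflect}
Let $x = (a,b,\phi) \in \uuu(Z)$ with $a$ and $b$ of width $\leq 1$.
\begin{enumerate}
\item There is a morphism $\rho: x \to x^+ = (a^+,b^+,\phi^+)$ with $x^+ \in \kkk(Z)$, whose components $\rho_a: a \to a^+$ and $\rho_b: b \to b^+$ are quasi-isomorphisms of the underlying complexes.
\item Every such morphism is a strong reflection.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose isomorphisms in $H^0\ttt$ from $a$ and $b$ to Postnikov objects $a^+$ and $b^+$. By Lemma \ref{lembound}, they are represented by closed morphisms $\rho_a$ and $\rho_b$ in $\fff$.

For any such $\rho_a$, its cone $c$ in $\fff$ has width $\leq 2$ and is contractible in $\ttt$. Let $z$ be a Postnikov object. Then $M(c,z)$ is acyclic for every $\ttt$-bimodule $M$. Using Lemma \ref{lembound}, we find the following for the three columns of $Z(c,z)$:
\begin{itemize}
\item $F\Delta(c,z) \simeq (\Delta/F\Delta)(c,z)[-1]$ has its cohomology in degrees $\geq 2$;
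\item $N_1(c,z)[-1]$ is acyclic;
\item $(N_2/FN_2)(c,z)[-2] \simeq FN_2(c,z)[-1]$ has its cohomology in degrees $\leq d-n+3 \leq -3$.
\end{itemize}
So $H^iZ(c,z) = 0$ for $-2 \leq i \leq 1$, and therefore
\begin{equation}\label{eqrefilter}
H^iZ(a^+,z) \lra H^iZ(a,z) \quad \text{is bijective for } -2 \leq i \leq 0.
\end{equation}

Taking $z = b^+$ and $i = 0$, we find a cocycle $\phi^+$ for which $\phi^+\rho_a$ is homotopic to $\rho_b\phi$. This proves (1). By Lemma \ref{lembound}, $\rho_a$ and $\rho_b$ induce bijections on $H^i\fff(-,z)$ for $i \leq 0$. Together with \eqref{eqrefilter}, \eqref{eqles} and the five lemma, this shows that $\rho$ induces bijections on $H^0\fff_Z(-,y)$ and $H^{-1}\fff_Z(-,y)$ for all $y \in \kkk(Z)$. This proves (2).
\end{proof}

Let $\ppp \subseteq H^0\fff$ be the full subcategory of Postnikov objects. By Lemma \ref{lembound}, forgetting filtrations is a comparison functor $(H^0\fff,\ppp) \to (D^b(X),D^b(X))$. We use it to identify $\ppp$, with its induced triangles, with $D^b(X)$. In particular we obtain a bifunctor on $D^b(X)$, given on Postnikov objects by
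$$H(a,b) = H^{-1}Z(a,b).$$
Consider the $\ttt$-bimodules $P = \Tot(\Delta \xrightarrow{\alpha} N_1)$ and $Q = \Tot(N_1 \xrightarrow{\beta} N_2)$.

\begin{lemma}\label{lemseq}
There are exact sequences of bifunctors on $D^b(X)$
\begin{gather*}
H^{-3}N_2 \lra H \lra H^{-1}P \lra H^{-2}N_2, \\
H^{-2}\Delta \lra H^{-2}Q \lra H \lra H^{-1}\Delta .
\end{gather*}
\end{lemma}

\begin{proof}
Evaluate on Postnikov objects the long exact sequences of
\begin{gather*}
0 \lra (N_2/FN_2)[-2] \lra Z \lra \Tot(F\Delta \to N_1) \lra 0, \\
0 \lra \Tot(N_1 \to N_2/FN_2)[-1] \lra Z \lra F\Delta \lra 0.
\end{gather*}
By Lemma \ref{lembound}, the cohomology of $\Delta/F\Delta$ lies in degrees $\geq 1$, and that of $FN_2$ in degrees $\leq -6$. So in the terms which occur we may replace $F\Delta$ by $\Delta$ and $N_2/FN_2$ by $N_2$.
\end{proof}

\begin{theorem}\label{thmglue}
The category $\kkk = \kkk(Z)$, with the induced triangles, is an Ext-finite triangulated category. There are fully faithful exact functors $i_1, i_2: D^b(X) \to \kkk$ such that
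$$\kkk = \langle i_1D^b(X), i_2D^b(X)\rangle \qquad \text{and} \qquad \Hom_{\kkk}(i_1a,i_2b) = H(a,b).$$
\end{theorem}

\begin{proof}
We verify the assumptions of Proposition \ref{proptria}. The two components of a $\kkk$-cone have width $\leq 1$, so (1) holds by Lemma \ref{lemreflect}.

For (2), let $a\langle 1\rangle$ be $a$ with the filtration $a\langle 1\rangle_{\leq i} = a_{\leq i+1}$. We have $Z(a\langle 1\rangle, b\langle 1\rangle) = Z(a,b)$, so $\langle 1\rangle$ is a dg automorphism of $\fff_Z$. The identity maps $a \to a\langle 1\rangle$ preserve filtrations and define a natural transformation $x \to x\langle 1\rangle$ on $\fff_Z$. The autoequivalence $[1]\langle 1\rangle$ of $\uuu(Z)$ and its inverse preserve $\kkk$. For $x \in \kkk$, the morphism $x[1] \to x[1]\langle 1\rangle$ is a reflection by Lemma \ref{lemreflect}(2). So $\Sigma$ is isomorphic to the restriction of $[1]\langle 1\rangle$, and it is an equivalence.

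The dg functors $i_1, i_2: \fff \to \fff_Z$ embed $\ppp$ into $\kkk$. The reflection of a $\ppp$-cone is a quasi-isomorphism to a Postnikov object, so by Lemma \ref{lemreflect}(2) these functors preserve it. Hence they are exact. The three terms of the triangle $i_2b \to x \to i_1a$ lie in $\kkk$ if $x$ does, so it gives an induced triangle. With \eqref{eqsod}, this yields the decomposition and the formula for $\Hom_{\kkk}(i_1a,i_2b)$. Finally, $\bigoplus_m H(a,b[m])$ is finite dimensional by Lemma \ref{lemseq}, so $\kkk$ is Ext-finite.
\end{proof}

\subsection{An obstruction on projective space}\label{parobs}

Let $X = \PP^d$ and $L = \omega_X^2$, and fix a rational point $p \in X$. For a Hochschild class $\gamma$ and an object $b$, we write $\gamma_b$ for the value at $b$ of the corresponding natural transformation. Choose a non-zero morphism $\ooo_p \to L[d]$, and let
$$\beta \in HH^d(X,L)$$
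be the direct image under the diagonal of the composition $\ooo_X \to \ooo_p \to L[d]$.

\begin{lemma}\label{lemclasses}
\leavevmode
\begin{enumerate}
\item There is a class $\alpha \in HH^d(X,\ooo_X)$ with $\alpha_{\ooo_p} \neq 0$.
\item For every such class, $\beta\alpha \neq 0$ in $HH^{2d}(X,L)$.
\item A class $\gamma \in HH^d(X,L)$ is determined by $\gamma_{\ooo_X} \in H^d(X,L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derived restriction of $\ooo_{\Delta}$ to $\{p\} \times X$ is $\ooo_p$. By adjunction,
$$\Ext^d_{X \times X}(\ooo_{\Delta},\ooo_{(p,p)}) = \Ext^d_X(\ooo_p,\ooo_p) \cong k,$$
and the composition of a class $\alpha$ with the quotient map $q: \ooo_{\Delta} \to \ooo_{(p,p)}$ corresponds to $\alpha_{\ooo_p}$. We also use, for a line bundle $E$, the local-to-global spectral sequence
$$H^i(X,\Lambda^jT_X \otimes E) \Longrightarrow HH^{i+j}(X,E),$$
and Bott's formula for the cohomology of $\Omega^j(m)$ on $\PP^d$, which holds over any field.

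(1) We have $H^i(X,\Lambda^jT_X) = 0$ for $i > 0$. So $HH^d(X,\ooo_X)$ is the space of sections of $\sExt^d(\ooo_{\Delta},\ooo_{\Delta}) = \ooo_X(d+1)$. This sheaf is globally generated. It surjects onto $\sExt^d(\ooo_{\Delta},\ooo_{(p,p)})$, because $\sExt^{d+1}(\ooo_{\Delta},-) = 0$. Hence $q\alpha \neq 0$ for some $\alpha$.

(2) The class $\beta\alpha$ is the composition of $q\alpha: \ooo_{\Delta} \to \ooo_{(p,p)}[d]$ with a morphism $\ooo_{(p,p)}[d] \to L_{\Delta}[2d]$. The latter is non-zero, since its direct image on $X$ is. Now $L_{\Delta} = \ooo_{\Delta} \otimes \omega_{X \times X}$, so this composition computes the Serre duality pairing between two one-dimensional spaces. It is therefore non-zero.

(3) The bundle $\Lambda^jT_X \otimes L = \Omega^{d-j}(-d-1)$ has no cohomology in degrees $< d$. So the direct image map $H^d(X,L) \to HH^d(X,L)$ is bijective, and $\gamma \mapsto \gamma_{\ooo_X}$ is its inverse.
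\end{proof}

\subsection{Non-existence of enhancements}\label{parnoenh}

We keep the notations of \S \ref{parobs} and suppose $d \geq 6$, so that $n = 2d \geq d+6$. Choose h-injective bimodules $N_1$ and $N_2$ with kernels $\ooo_{\Delta}[d]$ and $L_{\Delta}[2d]$. Represent a class $\alpha$ as in Lemma \ref{lemclasses}(1), and the class $\beta$, by morphisms $\Delta \to N_1 \to N_2$. Let $\kkk$ be the triangulated category of Theorem \ref{thmglue}.

\begin{theorem}\label{thmexist}
The category $\kkk$ has no enhancement.
\end{theorem}

\begin{proof}
Suppose $\ccc$ is an enhancement. Its full dg subcategories on the objects of $i_1D^b(X)$ and of $i_2D^b(X)$ are enhancements of $D^b(X)$. Enhancements of $D^b(X)$ are strongly unique \cite{LO}. This means that both subcategories are quasi-equivalent to $\ttt$, compatibly with the given identifications of their homotopy categories with $D^b(X)$. So $\ccc(i_1-,i_2-)[1]$ gives a $\ttt$-bimodule whose $H^{-1}$ is $H$. Since $\kkk$ is Ext-finite, this bimodule has a kernel $K \in D^b(X \times X)$ by \S \ref{parkernels}. This contradicts Proposition \ref{propnokernel}.
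\end{proof}

\begin{proposition}\label{propnokernel}
There is no $K \in D^b(X \times X)$ with an isomorphism of bifunctors $H(a,b) \cong \Hom(a[1],\Phi_K(b))$.
\end{proposition}

\begin{proof}
Suppose $K$ exists. By Yoneda's lemma, the sequences of Lemma \ref{lemseq} come from natural transformations
\begin{gather*}
\Phi_{N_2}(b)[-2] \lra \Phi_K(b) \lra \Phi_P(b) \lra \Phi_{N_2}(b)[-1], \\
b[-1] \lra \Phi_Q(b)[-1] \lra \Phi_K(b) \lra b,
\end{gather*}
which become exact after applying $\Hom(a,-)$ for any $a$. Taking for $a$ the shifts of $\ooo(-m)$ with $m \gg 0$, we see that they are exact on cohomology sheaves.

Let $b$ be a sheaf. Then $\Phi_{N_2}(b) = b \otimes L[2d]$. The object $\Phi_P(b)$ has cohomology $b$ in degrees $0$ and $1-d$, linked by $\alpha_b$. The object $\Phi_Q(b)[-1]$ has cohomology $b$ in degree $1-d$ and $b \otimes L$ in degree $2-2d$, linked by $\pm\beta_b$. By the two sequences, $\Phi_K(b) \to \Phi_P(b)$ is bijective on $\hhh^i$ for $i > 2-2d$, and $\Phi_Q(b)[-1] \to \Phi_K(b)$ is bijective on $\hhh^i$ for $i < 0$. We obtain isomorphisms, natural in $b$,
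\begin{equation}\label{eqtrunc}
\tau^{\geq 1-d}\Phi_K(b) \cong \Phi_P(b), \qquad \tau^{\leq 1-d}\Phi_K(b) \cong \Phi_Q(b)[-1].
\end{equation}

As in \cite{CS1}, this determines the cohomology sheaves of $K$. Indeed, for $m \gg 0$ we have $\hhh^i\Phi_K(\ooo(m)) = p_{2\ast}(\hhh^i(K) \otimes p_1^{\ast}\ooo(m))$, and these sheaves, together with the action of the morphisms $\ooo(m) \to \ooo(m+1)$, determine $\hhh^i(K)$. So the non-zero cohomology sheaves of $K$ are
$$\hhh^0(K) \cong \ooo_{\Delta}, \qquad \hhh^{1-d}(K) \cong \ooo_{\Delta}, \qquad \hhh^{2-2d}(K) \cong L_{\Delta}.$$

Let $\alpha' \in HH^d(X,\ooo_X)$ and $\beta' \in HH^d(X,L)$ be the extension classes of $\tau^{\geq 1-d}K$ and $\tau^{\leq 1-d}K$. The class $\alpha'$ factors through the morphism $(\tau^{\leq 1-d}K)[1] \to \ooo_{\Delta}[d]$, whose composition with $\beta'[d]$ is zero. Hence
$$\beta'\alpha' = 0.$$

On the other hand, the functors $\Phi_{\hhh^i(K)}$ send sheaves to sheaves, so the truncations of $K$ give the truncations of $\Phi_K(b)$. Take $b = \ooo_p$ in the first isomorphism of \eqref{eqtrunc}. Since $\alpha_{\ooo_p} \neq 0$, the object $\Phi_P(\ooo_p)$ is not the sum of its shifted cohomology sheaves, and so $\alpha'_{\ooo_p} \neq 0$. Take $b = \ooo_X$ in the second one. The automorphisms of $\ooo_X$ and $L$ are scalars, so $\beta'_{\ooo_X} = \lambda\beta_{\ooo_X}$ for some $\lambda \in k^{\times}$. By Lemma \ref{lemclasses}(3) we get $\beta' = \lambda\beta$, and then $\beta'\alpha' \neq 0$ by Lemma \ref{lemclasses}(2). This is a contradiction.
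\end{proof}

\begin{remark}\label{remtop}
A stable $\infty$-category with $\Q$-linear homotopy category is $\Q$-linear in a unique way, because the rational sphere spectrum is $H\Q$. The idempotent complete ones are modelled by dg categories over $\Q$ up to Morita equivalence \cite{Co}. Hence for $k = \Q$, the category $\kkk$ is not the homotopy category of any stable $\infty$-category, and the two enhancements in Theorem \ref{thmunique} remain inequivalent as stable $\infty$-categories.
\end{remark}

\section{Appendix: Counting exceptional objects}

In this appendix we prove the countability statement used in Theorem \ref{thmmoduli}. It is the classical argument that rigid modules have open orbits.

\begin{proposition}\label{propcount}
Let $k$ be algebraically closed and $X = \PP^d$. Up to isomorphism, $H^0\ddd_{\eta}$ has only countably many objects $x$ with $\Hom(x,x[1]) = 0$.
\end{proposition}

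\begin{proof}
The dg endomorphism algebra of $\ooo \oplus \dots \oplus \ooo(d)$ is quasi-isomorphic to the Beilinson algebra $B$. The restriction of $M_{\eta}[-1]$ corresponds to a finite dimensional complex $M$ of $B$-bimodules. So the standard exceptional collection of $\ddd_{\eta}$ is described by the finite dimensional dg algebra
$$A = \begin{pmatrix} B & M \\ 0 & B \end{pmatrix},$$
with idempotents $e_j$ for its members. Every object of $H^0\ddd_{\eta}$ is isomorphic to a one-sided twisted complex $(U,\delta)$, where $U$ is a finite sum of shifts of the modules $e_jA$. There are countably many choices of $U$, so we may fix one.

Let $E = \End_A(U)$, a finite dimensional dg algebra, and let $W \subseteq E^1$ be the affine variety defined by $d\delta + \delta^2 = 0$. The connected group $(E^0)^{\times}$ acts on $W$ by conjugating the total differential of $(U,\delta)$, and points in one orbit give isomorphic modules. Let $E_{\delta}$ be $E$ with the differential $d + [\delta,-]$. The stabilizer of $\delta$ is the unit group of $Z^0E_{\delta}$, so the orbit of $\delta$ has dimension $\dim E^0 - \dim Z^0E_{\delta} = \dim B^1E_{\delta}$. The tangent space of $W$ at $\delta$ is contained in $Z^1E_{\delta}$.

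If $x = (U,\delta)$ satisfies $\Hom(x,x[1]) = H^1E_{\delta} = 0$, it follows that the orbit of $\delta$ is dense in an irreducible component of $W$. There are finitely many components, and each contains at most one dense orbit.
\end{proof}

\end{document}
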